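\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coroll}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\uH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\lm}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}{\mathsf g}
\newcommand{\CA}{\mathcal A}
\newcommand{\CM}{\mathcal M}
\newcommand{\CT}{\mathcal T}

\begin{document}

\title[Triple periods below the Weyl exponent]
{Triple periods below the Weyl exponent and deformations of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the triple periods of two fixed Maass forms and a varying one on a compact hyperbolic surface. In every genus $\gen\ge2$ we save a power over the Weyl bound $T^{4/3}$, outside a set of Hausdorff dimension at most $4\gen-10/3$ in the $(6\gen-6)$-dimensional Teichm\"uller space. For a Weil--Petersson random surface of large genus we obtain the bound $T/\log T$. Both proofs study how the diagonal Hermitian form oscillates when the surface is deformed.
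\end{abstract}
\maketitle

\section{Introduction}

\subsection{Maass forms}
Let $Y=\G\backslash\uH$ be a compact oriented hyperbolic surface of genus $\gen$. Let $\{\phi_i\}$ be an orthonormal basis of Laplace eigenfunctions (Maass forms) on $Y$, with eigenvalues $(1-\lm_i^2)/4$. We view $Y$ as a point of the Teichm\"uller space $\CT_\gen$, which has real dimension $6\gen-6$. ``Almost every'' refers to the Lebesgue measure class on $\CT_\gen$.

\subsection{Triple products}
Fix Maass forms $\phi,\phi'$ with parameters $\tau,\tau'$, and put
$$
c_i=\int_Y\phi\phi'\phi_i\,dv,\qquad d_i=(1+|\lm_i|)^2e^{\pi|\lm_i|/2}|c_i|^2 .
$$
Up to bounded factors this is the normalization of Bernstein and Reznikov. They proved that $\sum_{|\lm_i|\le T}d_i\ll T^2$ \cite{BR1}, and that the sum over an interval of length $T^{1/3}$ around $T$ is $O(T^{5/3})$ \cite{BR2,BR3}. They conjectured that $d_i\ll|\lm_i|^\eps$. For Hecke--Maass forms, Watson's formula \cite{Wa} relates $d_i$ to a central value of a triple $L$-function.

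The exponent $5/3$ has since been lowered to the Weyl exponent $4/3+\eps$ in several settings. For $SL_2(\mathbb Z)$ this is due to Suvitie \cite{Su} when the fixed forms are holomorphic, and to Blomer, Jana and Nelson \cite{BJN} in general. For cocompact $\G$ and holomorphic fixed forms it is due to Adve, Bonifacio, Kravchuk, Maz\'a\v c, Pal, Radcliffe and Rogelberg \cite{A}. An interval of length $T^{1/3}$ contains about $T^{4/3}$ eigenvalues, so we must work with shorter intervals to go further.

\subsection{Results}
Call $Y$ \emph{sub-Weyl} if there is $\delta=\delta(Y)>0$ such that, for all Maass forms $\phi,\phi'$ on $Y$ and all $T\ge2$,
\begin{equation}\label{subweyl}
\sum_{||\lm_i|-T|\le T^\delta}d_i\ll_{Y,\phi,\phi'}T^{4/3-\delta}.
\end{equation}
Let $\mathcal E_\gen\subset\CT_\gen$ be the set of surfaces that are not sub-Weyl.

\begin{theorem}\label{thm1}
For every $\gen\ge2$ we have $\dim_H\mathcal E_\gen\le4\gen-\frac{10}3$. More generally, if $Z\subset\CT_\gen$ is a compact set of upper box dimension $s$, then
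$$\dim_H(\mathcal E_\gen\cap Z)\le\tfrac23(s+1).$$
\end{theorem}

Thus the exceptional set has codimension at least $2\gen-8/3$. Moreover, almost every member of \emph{any} submanifold of $\CT_\gen$ of dimension at least three is sub-Weyl.

Under a geometric hypothesis we can say much more. Let $\CM(\ell_0,\rho)$ be the class of surfaces with systole at least $\ell_0$ such that, for each $z\in\uH$, the elements of $\G$ moving $z$ by at most $\rho$ commute with each other.

\begin{theorem}\label{thm2}
For every $\ell_0>0$ there is $\rho$, independent of the genus, with the following property. For almost every $Y\in\CM(\ell_0,\rho)$, all $\phi,\phi'$ and all $T\ge2$,
\begin{equation}\label{logbound}
\sum_{||\lm_i|-T|\le1/\log T}d_i\ll_{Y,\phi,\phi'}\frac T{\log T}.
\end{equation}
\end{theorem}

\begin{coroll}
A Weil--Petersson random surface of genus $\gen$ satisfies \eqref{logbound}, for all $\phi,\phi'$ and $T$, with probability tending to $1$ as $\gen\to\infty$.
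\end{coroll}

Indeed, the systole is less than a small $\ell_0$ with probability $O(\ell_0^2)$, uniformly in $\gen$ \cite[Theorem 4.2]{Mi}. By Monk and Thomas \cite{MT}, with probability tending to $1$, at every point the loops shorter than $\frac14\log\gen$ are powers of a single loop.

\subsection{Remarks}
1) Length $\asymp1/\log T$ is the shortest at which B\'erard's theorem \cite{Be} counts eigenvalues. The bound \eqref{logbound} is the Bernstein--Reznikov conjecture on average over such intervals, with $\eps=0$.

2) We do not prove that $\mathcal E_\gen$ is empty, nor the conjecture for individual $d_i$. Our constants are ineffective. Arithmetic surfaces form a countable set, so the theorems say nothing about $L$-functions.

3) Theorem \ref{thm1} uses the Hal\'asz--Montgomery large values method \cite{Mo} and Bourgain--Demeter decoupling \cite{BD}. The iteration behind Theorem \ref{thm2} is also modelled on decoupling arguments. Twisted horocycle integrals were studied in \cite{V,FFT}. Chatzakos and Dimakis \cite{CD} use a Borel--Cantelli argument in the base point for the hyperbolic circle problem, and they suggest averaging over Teichm\"uller space.

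\section{The method}

We bound a short sum of the $d_i$ by the norm of an oscillatory integral along long horocycles. When $Y$ is deformed, different pieces of this integral oscillate with different frequencies, so they can rarely be in phase. Sections \ref{reps} and \ref{herm} recall the setting of \cite{BR1}.

\subsection{Automorphic representations}\label{reps}
Let $G=PGL_2(\R)$, and give $X=\G\backslash G$ its invariant probability measure. Write $p(x,y)\in G$ for the map $u\mapsto x+yu$, and $n_x=p(x,1)$. We realize the representation $V_\lm$ on smooth densities of weight $h=(1-\lm)/2$ on $\R\cup\{\infty\}$, so that $\pi(g^{-1})w(x)=|g'(x)|^hw(gx)$. This space contains the Schwartz functions.

We may assume that $\phi,\phi'$ are non-constant and that $\tau,\tau'\in i\R\cup(-1,0)$. Let $h,h'$ be their weights, and put $\theta=\operatorname{Re}(h+h')-1\in[0,1)$. The form $\phi$ defines a realization $\nu:V_\tau\to C^\infty(X)$, with $\nu(w)(g)=D(\pi(g)w)$ for a $\G$-invariant functional $D$. Similarly $\phi'$ defines $D'$. Since $X$ is compact, the tempered distributions $D\circ\pi(g)$, $g\in G$, form a bounded family.

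\subsection{Hermitian forms}\label{herm}
For $w\in V_\tau\otimes V_{\tau'}$ put
$$r_\Delta(w)(g)=(D\otimes D')(\pi(g)w),\qquad H_\Delta(w)=\|r_\Delta(w)\|_{L^2(X)}^2 .$$
Let $\lm\in i\R$ and $h''=(1-\lm)/2$. Using the coordinate $\xi=1/z$ for the third variable $z$, the model trilinear functional is the pairing with
$$
I_\lm w(\xi)=\iint w(x,y)|x-y|^{h+h'-h''-1}|1-\xi x|^{h+h''-h'-1}|1-\xi y|^{h'+h''-h-1}dx\,dy .
$$
By uniqueness, the automorphic functional attached to $\phi_i$ is $a_i$ times the model one. Bessel's inequality gives
\begin{equation}\label{bessel}
\sum_{\lm_i\in i\R}|a_i|^2\int|I_{\lm_i}w(\xi)|^2d\xi\ll H_\Delta(w).
\end{equation}
On spherical vectors the model functional is a fixed non-zero multiple of
$$
\G(\tfrac{1+\tau-\tau'-\lm}4)\G(\tfrac{1-\tau+\tau'-\lm}4)\G(\tfrac{1-\tau-\tau'+\lm}4)\G(\tfrac{1-\tau-\tau'-\lm}4)\big/\G(\tfrac{1-\lm}2);
$$
see the appendix of \cite{BR1}. The defining integral converges absolutely for our $\tau,\tau'$. By Stirling's formula, $d_i\asymp|a_i|^2|\lm_i|^{2\theta}$ for large $i$.

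\subsection{Formulas for test vectors}
Fix a non-zero smooth function $\chi$, supported in a sufficiently small neighbourhood of $(1,-1)$, with $\chi(x,y)|x-y|^{h+h'-3/2}\ge0$. Put
$$
w^0_T=\chi(x,y)|x-y|^{-iT/2},\qquad
W_J=\sum_{j=0}^{J-1}\sum_{u=0}^{2^j-1}2^{-j(1-iT)/2}\,\pi\big(p(2^{-j}u,2^{-j})\big)w_T^0 .
$$
Let $\lm=iT'$, $|T'-T|\le c/J$ and $|\xi|\le c/T$, where $c$ is a small constant. The term $(j,u)$ contributes $2^{-j}2^{-ij(T'-T)/2}(C_\chi+O(c))$ to $I_\lm W_J(\xi)$, with $C_\chi>0$. Hence $|I_\lm W_J(\xi)|\gg J$, and for large $T$ the inequality \eqref{bessel} gives
\begin{equation}\label{window}
\sum_{||\lm_i|-T|\le c/J}d_i\ll T^{1+2\theta}J^{-2}H_\Delta(W_J).
\end{equation}

\subsection{Horocycle integrals}
Let $M$ be large. A quantity is \emph{negligible} if it is $O(M^{-A})$ for every $A$. Fix a real Schwartz function $\psi$ with $\hat\psi=1$ on $[-1,1]$. Let $D_1,\dots,D_n$ be $\G$-invariant functionals of weights $h_j$, and define $F_j\in C^\infty(X)$ by $F_j(g)=D_j(\pi(g)\psi)$.

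Suppose that $w=ae^{iM\Phi}$ is supported in a fixed bounded subset of $\R^n$, and that $|\partial_j\Phi|\le1/2$ on its support. Integration by parts shows that convolution with $\prod_jM\psi(Mx_j)$ changes $w$ negligibly in every Schwartz seminorm. Also $M\psi(M(\cdot-x))=M^{1-h_j}\pi(p(x,1/M))\psi$. So for all $\mathbf g=(g_j)\in G^n$,
\begin{equation}\label{horo}
\Big(\bigotimes_jD_j\Big)(\pi(\mathbf g)w)=M^{\sum(1-h_j)}\int w(x)\prod_jF_j\big(g_jp(x_j,\tfrac1M)\big)dx+O(M^{-10}).
\end{equation}
The implied constant is polynomial in the sup norms of finitely many derivatives of $a$ and $\Phi$.

\subsection{Deformations}\label{deform}
We use standard facts from \cite{AB,IT}. Choose a real basis $\mu_j$ of harmonic Beltrami differentials for $\G$, and extend it to $\C$ by reflection. For small $t\in\C^{6\gen-6}$ let $f_t$ be the quasiconformal map of the sphere that has coefficient $\sum t_j\mu_j$ and fixes $0,1,\infty$. Then $f_t(x)$ is jointly continuous and is holomorphic in $t$. For real $t$ the group $\G_t=f_t\G f_t^{-1}$ is Fuchsian, and $t\mapsto Y_t=\G_t\backslash\uH$ is a chart of $\CT_\gen$.

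It suffices to prove both theorems for $t$ in a small real ball $U$. All estimates below are uniform on a neighbourhood of $\bar U$.

Fix a relatively compact open set $\Omega\subset G$ with $\G_t\Omega=G$ for all these $t$. Every smooth function on $X_t=\G_t\backslash G$ is the Poincar\'e series of a function in $C_c^\infty(\Omega)$. Fourier expansion in finitely many charts gives functions $\omega_l$, $l\ge1$, with a common compact support and $\|\omega_l\|_{C^j}\ll_jl^j$, such that every $F\in C^\infty(X_t)$ is a series in
$$F^l_t(g)=\sum_{\gamma\in\G_t}\omega_l(\gamma g)$$
with rapidly decreasing coefficients. So we never need to follow an eigenfunction as $t$ varies.

Fix a real base point $t_1$. For $g\in G$ put
$$
f^g_t=g^{-1}f_tf_{t_1}^{-1}g,\qquad v^g=\nabla_tf_t^g\big|_{t=t_1},\qquad x_t=M\int_{x-1/2M}^{x+1/2M}f_t^g(u)\,du .
$$
For $g$ in a compact set and $x$ bounded, $f^g_t(x)$ and $x_t$ are bounded on a fixed complex ball about $t_1$. Hence their $t$-derivatives are $O(1)$. For real $t$, the map $x\mapsto x_t$ is a $C^1$ change of variable.

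\begin{lemma}\label{motion}
Let $g$ lie in a compact set, let $x,x'$ be bounded, and let $t$ be real with $|t-t_1|\le1/\log M$. Then $|x_t-x'_t|+M^{-1}\asymp|x-x'|+M^{-1}$, and
\begin{align*}
\partial_t^\alpha(x_t-x_t')&\ll(|x-x'|+M^{-1})(\log M)^{|\alpha|},\\
\partial_t^\alpha(x_t-f_t^g(x))&\ll M^{-1}(\log M)^{|\alpha|},\\
\partial_t^\alpha\big[F_t^l(gp(x_t,\tfrac1M))\,\partial_xx_t\big]&\ll(l\log M)^{|\alpha|}.
\end{align*}
Moreover $v^g$ has modulus of continuity $O(r\log(1/r))$ on bounded sets.
\end{lemma}

\begin{proof}
For $x\ne x'$ the function $f_t^g(x)-f^g_t(x')$ is holomorphic, bounded and zero-free on a fixed complex ball. Apply Harnack's inequality to $\log(C/|f_t^g(x)-f^g_t(x')|)$. For complex $|t-t_1|\le2/\log M$ this gives
$$|f_t^g(x)-f^g_t(x')|\asymp|x-x'|\quad\text{if }|x-x'|\ge1/M,$$
and the bound $O(1/M)$ otherwise. Cauchy's estimates now prove every assertion except the bound for $F_t^l$.

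Let $m_t$ be the M\"obius map that agrees with $f_tf_{t_1}^{-1}gp(x,1/M)$ at $0,1,\infty$. The map $p(x_t,1/M)^{-1}g^{-1}m_t$ sends these three points to
$$M(f^g_t(x)-x_t),\qquad M(f_t^g(x+1/M)-x_t),\qquad M(f_t^g(\infty)-x_t).$$
These points are uniformly separated on the sphere. So this map stays in a compact subset of $PGL_2(\C)$, and its $t$-derivatives are $O((\log M)^{|\alpha|})$.

Choose $\gamma\in\G_{t_1}$ with $g_1=\gamma gp(x,1/M)\in\Omega$, and let $\gamma_t$ be the corresponding element of $\G_t$. Then $\gamma_tm_t$ agrees with $f_tf_{t_1}^{-1}g_1$ at $0,1,\infty$, so it is bounded together with its derivatives. Finally, $F_t^l$ is $\gamma_t$-invariant, and its $j$-th derivatives in $(t,g)$ are $O(l^j)$ on compact sets.
\end{proof}

The function $v^g$ is the pull-back by $g$ of a continuous vector field on $\R\cup\{\infty\}$, with values in the cotangent space of $\CT_\gen$ at $t_1$. Subtract the quadratic field that agrees with it at $0,1,\infty$, and call the result $\tilde v^g$. Let $P^g$ be the leading coefficient of that quadratic field. For $\gamma\in\G_{t_1}$ the difference $v^{\gamma g}-v^g$ is quadratic, so $\tilde v^g$ depends only on $\G_{t_1}g$. Comparing normalizations gives
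\begin{equation}\label{zoom}
v^g(b+ru)=(1-u)v^g(b)+uv^g(b+r)+r^2u(u-1)P^g+r\,\tilde v^{gp(b,r)}(u).
\end{equation}

\section{Proof of Theorem \ref{thm1}}

Let $M$ be a power of $2$, let $T\asymp M$, and put $R=M^{1/3}$. Fix a small $\kappa>0$ and a much smaller $\eps>0$. Constants $C$ in exponents are absolute.

The translate of $w^0_T$ by $\iota:x\mapsto1/x$ is
$$w_T=\chi_1e^{iT\Phi},\qquad\Phi(x,y)=-\tfrac12\log|1/x-1/y|,$$
where $\chi_1$ is fixed and supported near $(1,-1)$. For $F,F'\in C^\infty(X)$ put
$$\CA(w)(g)=\iint w(x,y)F\big(gp(x,\tfrac1M)\big)F'\big(gp(y,\tfrac1M)\big)dx\,dy .$$
Use \eqref{window} with $J=1$, and then \eqref{horo}. For $M/2\le T\le M$, and for $F,F'$ depending only on $\phi,\phi'$, we get
\begin{equation}\label{red1}
\sum_{||\lm_i|-T|\le c}d_i\ll R^9\|\CA(w_T)\|_2^2+1 .
\end{equation}
So we must save a power over $\|\CA(w_T)\|_2^2\ll R^{-5}$. Until Section \ref{end1} we take $F=F_t^l$ and $F'=F_t^{l'}$ with $l,l'\le R^\eps$.

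\subsection{A mean value estimate}

\begin{lemma}\label{L6}
For $|\omega|\asymp1$, $L\ge1$ and $\|F\|_{C^1}\le1$,
$$\mathcal N(L):=\Big\|\int_0^Le^{i\omega u}F(gn_u)\,du\Big\|_{L^6(X)}\ll_\eps L^{1/2+\eps}.$$
\end{lemma}

\begin{proof}
For an interval $I\subset[0,L]$ and $z\in\R^2$ put
$$E_I(z,g)=\int_Ie^{i\omega(u+z_1u/L+z_2u^2/L^2)}F(gn_u)\,du .$$
Let $|z|\le L/10$ and $m(u)=(1+z_1/L)u/(1-z_2u/L^2)$. The phase above is $\omega m(u)+O(|z|^2/L)$, and $mn_u=n_{m(u)}b$ with $b=1+O(|z|/L)$. Changing variables gives $E_I(z,g)=E_I(0,gm^{-1})+O(1+|z|^2)$. Hence
$$\|E_I(z,\cdot)\|_6=\mathcal N(|I|)+O(1+|z|^2).$$
This also holds, trivially, for $|z|>L/10$.

Cut $[0,L]$ into $K=\lfloor L^{1/10}\rfloor$ equal intervals $I$. For each $g$, decoupling for the parabola \cite{BD} states that
$$\|E_{[0,L]}\|_{L^6(|z|\le K^2)}\ll_\eps K^\eps\Big(\sum_I\|E_I\|^2_{L^6((1+|z|/K^2)^{-100}dz)}\Big)^{1/2}.$$
Taking $L^6$ norms in $g$ gives $\mathcal N(L)\ll_\eps K^{1/2+\eps}(\mathcal N(L/K)+K^4)$. By induction, $\mathcal N(L)\ll L^{1/2+2\eps}$.
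\end{proof}

It follows that, for $|\alpha|\asymp1$, $\beta\ll1$ and any interval $I\subset[-R^{\eps-1},R^{\eps-1}]$,
\begin{equation}\label{chirp}
\Big\|\int_Ie^{iM(\alpha u+\beta u^2)}F\big(gp(x_0+u,\tfrac1M)\big)du\Big\|_6\ll R^{-2+C\eps}.
\end{equation}
To see this, absorb $n_{x_0}$ into $g$ and let $m(u)=u/(1-\beta u/\alpha)$. Then $mp(u,1/M)=p(m(u),1/M)b$ with $b=1+O(R^{\eps-1})$. Dropping $b$ costs $O(R^{-2+3\eps})$. The phase equals $M\alpha m(u)$ plus a function of total variation $O(R^{3\eps})$, which we remove by partial integration. Now take $Mm(u)$ as the variable and apply Lemma \ref{L6} with $L\ll R^{2+\eps}$.

\subsection{Wave packets}
Introduce coordinates $z,\zeta$ by $1/x=z+\zeta$ and $1/y=z-\zeta$. A smooth partition of unity at scale $1/R$ gives
$$w_T=\sum_zw_z,\qquad w_z=\sum_\zeta w_{z,\zeta},$$
where $z,\zeta\in R^{-1}\mathbb Z$, $|z|\le1/5$ and $|\zeta-1|\le1/5$.

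The map $\CA$ intertwines diagonal translations with the unitary action of $n_\xi$ on $L^2(X)$. Since $(\partial_x+\partial_y)\Phi=z$, we have $(\partial_x+\partial_y-iTz)^kw_z\ll_kR^{2k}$. So, up to a negligible error, the spectra of the $\CA(w_z)$ under $n_\xi$ lie in intervals of length $R^{2+\eps}$ whose centres are $T/R\asymp R^2$ apart. Therefore
\begin{equation}\label{lines}
\|\CA(w_T)\|_2^2\ll R^\eps\sum_z\|\CA(w_z)\|_2^2+R^{-10}.
\end{equation}

For a function $A$ on $X$, let $\|A\|_g^2$ be the mean of $|A(gn_\xi)|^2$ over $|\xi|\le R^{2\eps-1}$.

\begin{lemma}\label{packet}
We have $\big(\int_X\|\CA(w_{z,\zeta})\|_g^3\,dg\big)^{1/3}\ll R^{-4+C\eps}$.
\end{lemma}

\begin{proof}
Let $(x_0,y_0)$ be the centre of $w=w_{z,\zeta}$, and put $u=R(x-x_0,y-y_0)$. Since $T\asymp R^3$, Taylor's formula gives
$$w=a(u)e^{i(\ell\cdot u+R\langle Bu,u\rangle/2)},\qquad B=\tfrac TM\operatorname{Hess}\Phi(x_0,y_0).$$
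Here $|\ell_1|,|\ell_2|\asymp R^2$, and $a$ lies in a bounded subset of $C_c^\infty$. At $(1,-1)$ the inverse Hessian of $\Phi$ is $\left(\begin{smallmatrix}-3&1\\1&-3\end{smallmatrix}\right)$. As the support of $\chi$ is small, we can write $B^{-1}=B_1^{-1}+\beta\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$, with $B_1$ diagonal and with $B_1,B_1^{-1},\beta$ bounded.

The Fourier transform of $a(u)e^{iR\langle Bu,u\rangle/2}$ is $R^{-1}a^*(\eta/R)e^{-i\langle B^{-1}\eta,\eta\rangle/2R}$. Here $a^*$ is a constant multiple of $(e^{i\langle B^{-1}\partial,\partial\rangle/2R}a)\circ B^{-1}$, so $a$ is bounded in the Schwartz space if and only if $a^*$ is. Consequently
$$\widehat w(\ell+\eta)=e^{-i\beta(\eta_1+\eta_2)^2/2R}\,\widehat{w'}(\ell+\eta),\qquad w'=a'(u)e^{i(\ell\cdot u+R\langle B_1u,u\rangle/2)},$$
with $a'$ bounded in the Schwartz space.

With negligible error we may cut the multiplier off smoothly to $|\eta_1+\eta_2|\le R^{1+\eps}$. Then $\CA(w)$ is obtained from $\CA(w')$ by a convolution along $n_\xi$. This convolution has norm at most $1$ on $L^2(\R)$, and its kernel has negligible mass on $|\xi|\ge R^{2\eps-1}$. So it suffices to bound $\|\CA(w')\|_3$.

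In the phase of $w'$ the variables separate. Restrict to $|u_1|,|u_2|\le R^\eps$ and remove $a'$ by partial integration. H\"older's inequality and \eqref{chirp} give the claim.
\end{proof}

\subsection{Frequencies of the packets}
Fix $(T_1,t_1)$. On the ball $\mathcal B=\{|\sigma|\le R^{1-\kappa}\}$ we use the coordinate
$$\sigma=(T-T_1,\ T_1(t-t_1)).$$
Write $A_{z,\zeta}(\sigma)$ for $\CA(w_{z,\zeta})$ at the parameters $(T,t)$, viewed as a function on $G$.

Let $g\in\Omega$ and $|\xi|\le R^{2\eps-1}$. Then $A_{z,\zeta}(\sigma)(gn_\xi)$ is the integral of $w_{z,\zeta}(x-\xi,y-\xi)$ against $F(gp(x,1/M))F'(gp(y,1/M))$. Replace $x,y$ by $x_t,y_t$ and apply Lemma \ref{motion}. Each $\sigma$-derivative of the amplitude gains a factor $R^{-2}$. The phase $T\Phi(x_t-\xi,y_t-\xi)$ has $k$-th derivatives $O(M^{1-k})$ in $\sigma$, and its gradient is $q_{z,\zeta}+O(R^{3\eps-1})$, where
$$q_{z,\zeta}=-\frac12\Big(\log2\zeta,\ \frac{v^{g\iota}(z+\zeta)-v^{g\iota}(z-\zeta)}{2\zeta}\Big).$$

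So $e^{-i\sigma\cdot q_{z,\zeta}}A_{z,\zeta}(\sigma)(gn_\xi)$ has $k$-th derivatives $O(R^{(3\eps-1)k})$. If $\eps<\kappa/4$, it agrees on $\mathcal B$ with a polynomial of bounded degree, up to $O(R^{-20})$. Polynomial interpolation gives
\begin{equation}\label{frozen}
A_{z,\zeta}(\sigma)(gn_\xi)=\sum_jL_j(\sigma)\,e^{i(\sigma-\sigma_j)\cdot q_{z,\zeta}}A_{z,\zeta}(\sigma_j)(gn_\xi)+O(R^{-20}).
\end{equation}
There are $O(1)$ nodes $\sigma_j\in\mathcal B$, and the functions $L_j$ are bounded. The nodes and the $L_j$ do not depend on $z,\zeta,g,\xi$.

Put $\beta_z(g,\sigma)=R^{-1}\big|\sum_\zeta e^{i\sigma\cdot q_{z,\zeta}}\big|$.

\begin{lemma}\label{decay}
There is $c_0\in(0,1/2]$, depending only on $U$, such that
$$R^{-1}\sum_z\beta_z(g,\sigma)\ll R^{-c_0\kappa}$$
for $g\in\Omega$ and $R^\kappa\le|\sigma|\le2R^{1-\kappa}$.
\end{lemma}

\begin{proof}
Write $\sigma=(\sigma_0,\Lambda e)$ with $|e|=1$ and $\Lambda\ge0$, and put $v=e\cdot v^{g\iota}$.

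\emph{A sublevel estimate.} The functions $e\cdot\tilde v^{g'}|_{[0,1]}$ form a compact family as $e$, $t_1$ and $g'\in G$ vary. None of them is affine. Otherwise the third distributional derivative of $e\cdot v^1$ would vanish on an arc. This derivative is invariant under $\G_{t_1}$, which acts minimally on the circle, so it would vanish everywhere. Then $e\cdot v^1$ would be quadratic, and $e$ would be the zero tangent vector. By \eqref{zoom}, every interval of small length $r$ therefore contains points $x,x+2k$ with
$$|v(x)-2v(x+k)+v(x+2k)|\gg r.$$

Consider $\mathcal G=v(x_1)+v(x_2)-v(x_3)-v(x_1+x_2-x_3)$ on a cube of small side $r$. Taking a mixed difference in $x_1,x_2$ shows that $\sup|\mathcal G|\gg r$. By \eqref{zoom}, in rescaled coordinates $\mathcal G/r$ is an affine function plus a member of a bounded equicontinuous family. Hence the functions $\mathcal G/\sup|\mathcal G|$ are equicontinuous. So there is a fixed $K$ such that $|\mathcal G|\ge r/K$ on one of the $K^3$ subcubes of side $r/K$. Iterating, we find $c_1\in(0,1)$ such that, on any cube of small side $r$,
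\begin{equation}\label{sublevel}
\operatorname{vol}\{|\mathcal G|\le\eta r\}\ll\eta^{c_1}r^3\qquad(\eta>0).
\end{equation}

\emph{The exponential sum.} By the modulus of continuity of $v$, we may replace both sums by integrals, with error $O(R^{-\kappa/2})$. It remains to save a fixed power of $|\sigma|$ in $\int|\int e^{i\sigma\cdot q}d\zeta|\,dz$.

Suppose first that $\Lambda\le|\sigma|^{3/4}$. On a $\zeta$-interval of length $|\sigma|^{-7/8}$, the part of the phase involving $v$ varies by $O(|\sigma|^{-1/9})$. The factor $\zeta^{-i\sigma_0/2}$ has mean $O(|\sigma|^{-1/8})$ there. This suffices.

Now suppose that $\Lambda>|\sigma|^{3/4}$. Cut the region into squares $I\times I'$ of side $r=|\sigma|^{-2/3}$ in the variables $x=z+\zeta$, $y=z-\zeta$. Squares meeting the boundary contribute $O(r)$. On a square with centre $(x_0,y_0)$,
$$\sigma\cdot q=\alpha\,(v(x)-v(y))+\text{affine}+O(|\sigma|^{-1/4}),\qquad\alpha=-\frac{\Lambda}{2(x_0-y_0)}.$$
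Up to this error the inner integral is a convolution. By the inequality $\|f*f'\|_2\ll\|\hat f\|_4\|\hat f'\|_4$, the square contributes $O(r^2\mathcal U(\alpha)^{1/4})$, where
$$\mathcal U(\alpha)=r^{-3}\int_{x_1,x_2,x_3,\,x_1+x_2-x_3\in I}e^{i\alpha\mathcal G}\ \ge0 .$$
Fix $I$ and vary $I'$. The values of $\alpha$ lie in $[-\Lambda,\Lambda]$ and are spaced $\asymp\Lambda r$ apart. Also $\mathcal U'\ll r\log(1/r)$. Comparing the sum with an integral in $\alpha$ and using \eqref{sublevel}, we get
$$r\sum_{I'}\mathcal U(\alpha)\ll|\sigma|^{-1/4}+r^{-3}\int_{I^3}\min(1,|\Lambda\mathcal G|^{-1})\ll|\sigma|^{-1/4}+(\Lambda r)^{-c_1}.$$
Since $\Lambda r\ge|\sigma|^{1/12}$, H\"older's inequality finishes the proof.
\end{proof}

\subsection{Large values}\label{end1}
Let $E\subset\mathcal B$ be an $R^\kappa$-separated set with $|E|\le R^{c_0\kappa/6}$. Fix $z$ and $g$. By its Gram matrix, the matrix $(e^{i\sigma\cdot q_{z,\zeta}})_{\sigma\in E,\,\zeta}$ has squared operator norm $O(R\,b_z(g))$, where
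$$b_z(g)=1+\sum_{\sigma\ne\sigma'\in E}\beta_z(g,\sigma-\sigma').$$
So \eqref{frozen} gives
$$\sum_{\sigma\in E}\Big\|\sum_\zeta A_{z,\zeta}(\sigma)\Big\|_g^2\ll R\,b_z(g)\sum_{j,\zeta}\|A_{z,\zeta}(\sigma_j)\|_g^2+R^{-20}.$$
Since $\beta_z\ll1$, Lemma \ref{decay} implies
$$\sum_z\|b_z\|_{L^3(\Omega)}\ll R(1+|E|^2R^{-c_0\kappa/3})\ll R.$$
Integrate over $g\in\Omega$, apply H\"older's inequality with Lemma \ref{packet}, and sum over $z$. By \eqref{lines},
\begin{equation}\label{large}
\sum_{\sigma\in E}\|\CA(w_T)\|_{L^2(X_t)}^2\ll R^{3}\cdot R^{-8+C\eps}=R^{-5+C\eps}.
\end{equation}

Choose $\eps$ with $(C+1)\eps<c_0\kappa/6$. Call $(T,t)$ \emph{bad} if $\|\CA(w_T)\|_2^2\ge R^{-5-\eps}$ for some $l,l'\le R^\eps$. For large $M$, \eqref{large} shows that no single pair $l,l'$ has $\lfloor R^{c_0\kappa/6}\rfloor$ bad points in $\mathcal B$ that are $R^\kappa$-separated. So the bad points of $\mathcal B$ lie in at most $R^\kappa$ balls of radius $R^\kappa$.

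The set $[M/2,M]\times(Z\cap U)$ is covered by $O(R^{(2+\kappa)(s+1+\kappa)})$ balls $\mathcal B$. Let $Z_M$ be the set of $t\in Z\cap U$ such that $(T,t)$ is bad for some $T\in[M/2,M]$. Then $Z_M$ is covered by $O(R^{(2+\kappa)(s+1+\kappa)+\kappa})$ balls of radius $O(R^{\kappa-3})$. Summing over dyadic $M$,
$$\dim_H\big(\limsup_MZ_M\big)\le\frac{(2+\kappa)(s+1+\kappa)+\kappa}{3-\kappa}.$$

Let $t\in Z\cap U$ lie outside this set, and take any $F,F'\in C^\infty(X_t)$. Expand them in the $F^l_t$. The terms with $l>R^\eps$ are negligible, so $\|\CA(w_T)\|_2^2\ll R^{-5-\eps}$. By \eqref{red1}, the bound \eqref{subweyl} holds with $\delta=\eps/6$.

Thus $\mathcal E_\gen\cap Z\cap U\subset\limsup Z_M$ for every choice of $\kappa$. Letting $\kappa\to0$ gives the dimension bound $\frac23(s+1)$. The case $s=6\gen-6$ is the first assertion of Theorem \ref{thm1}. \qed

\section{Proof of Theorem \ref{thm2}}

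Let $S\ge2$. We say that a pair $(a,\Phi)$ of smooth functions has \emph{size $S$} if:
\begin{itemize}
\item $a$ is supported in $[-3,3]^4$, and $\Phi$ is real and defined on the $1/S$-neighbourhood of the support of $a$;
\item both have $C^A$ norm at most $S$, and $|\partial_j\Phi|\ge1/S$ for $j=1,\dots,4$.
\end{itemize}
Here $A$ is a large integer, which may increase from one statement to the next.

\begin{prop}\label{four}
For every $\ell_0$ there is $\rho$ such that almost every $Y\in\CM(\ell_0,\rho)$ has the following property. Let $F_1,\dots,F_4\in C^\infty(X)$. Then
$$\int a(x)e^{iM\Phi(x)}\prod_{j=1}^4F_j\big(g_jp(x_j,\tfrac1M)\big)dx\ll S^AM^{-7/4},$$
uniformly for $M=N^{32}$ with $N\in\mathbb N$, for $g_j\in G$, and for pairs of size $S$.
\end{prop}

We prove this by bounding high moments in $t$. The geometric input is that the covectors $v^g(x)$ satisfy few approximate linear relations.

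\subsection{Counting relations}
Give the cotangent space of $\CT_\gen$ the norm dual to the Teichm\"uller norm. Put
$$\varphi_u=\frac{u(u-1)\,d\zeta^2}{\zeta(\zeta-1)(\zeta-u)},$$
which depends continuously on $u\in[0,1]$ in $L^1(\C)$. Let $\Theta_\G:L^1(\uH)\to L^1(\G\backslash\uH)$ be the Poincar\'e series operator on quadratic differentials. It is a contraction. The first variation formula for quasiconformal maps \cite[Chapter 4]{IT} gives, for real $b_j$,
\begin{equation}\label{norm}
\Big\|\sum_jb_j\tilde v^{g_j}(u_j)\Big\|=\frac2\pi\Big\|\Theta_\G\sum_jb_j\,g_{j*}\varphi_{u_j}\Big\|_{L^1(Y)}.
\end{equation}

\begin{lemma}\label{one}
Given $m$ and $\ell_0$, there are $K\ge2$, $\rho$ and $\eta_0>0$ with the following property. Let $Y\in\CM(\ell_0,\rho)$ and $g_1,\dots,g_m\in G$. Let $W$ be a real space of covectors with $\dim W\le3m$, and fix $m$ signs. Then the set
$$\Big\{u\in[0,1]^m:\ \operatorname{dist}\Big(\sum_j\pm\tilde v^{g_j}(u_j),\,W\Big)\le\eta_0\Big\}$$
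meets at most $K^{m/2+1}$ of the closed grid cubes of side $1/K$.
\end{lemma}

\begin{proof}
Fix $K$ large in terms of $m$ and $\ell_0$. Suppose there are counterexamples with $\rho\to\infty$ and $\eta_0\to0$. We pass to subsequences freely. Choosing a point in each cube that is met and taking limits, we get a finite set $Z$ that meets more than $K^{m/2+1}$ cubes.

\emph{The limit surfaces.} Group the indices into clusters $\mathcal C$: two indices lie in the same cluster when the images of the corresponding $g_j$ in $Y$ stay a bounded distance apart. For each cluster, multiply the $g_j$ on the left by elements of $\G$ and conjugate $\G$. We may then assume that these $g_j$ converge, and that $\G$ converges in the Chabauty topology to a group $\G_{\mathcal C}$. This group is abelian, and its non-trivial elements have translation length at least $\ell_0$. So it is trivial or cyclic hyperbolic.

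For $u\in Z$ put
$$\mathbf q(u)=\Big(\Theta_{\G_{\mathcal C}}\sum_{j\in\mathcal C}\pm g_{j*}\varphi_{u_j}\Big)_{\mathcal C}\in\bigoplus_{\mathcal C}L^1(\G_{\mathcal C}\backslash\uH).$$
For convergent data, the $L^1$ norms in \eqref{norm} converge to the corresponding norms in this direct sum. For continuous compactly supported differentials this is clear: only boundedly many group elements matter, and different clusters eventually have disjoint supports. The general case follows because $\Theta$ is a contraction. Any $3m+1$ vectors in $W$ satisfy a linear relation with unit coefficient vector. Passing to the limit, we see that the $\mathbf q(u)$, $u\in Z$, span a space of dimension at most $3m$.

\emph{Poles.} Choose at most $3m$ points $u'\in Z$ whose images span this space. Let $\mathcal P_{\mathcal C}$ consist of the limit set of $\G_{\mathcal C}$, which has at most two points, and the orbits of $g_j\{0,1,\infty,u'_j\}$ for $j\in\mathcal C$ and the chosen $u'$.

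The Poincar\'e series above extend meromorphically to the complement of the limit set in the sphere. Their poles lie in $\mathcal P_{\mathcal C}$, since this is true for the spanning vectors. Hence, for $u\in Z$ and $j\in\mathcal C$, one of the following holds:
\begin{itemize}
\item[(i)] $g_ju_j\in\mathcal P_{\mathcal C}$;
\item[(ii)] $g_ju_j\in\G_{\mathcal C}\,g_{j'}u_{j'}$ for another index $j'\in\mathcal C$.
\end{itemize}
Otherwise the pole at $g_ju_j$ could not cancel.

\emph{Counting.} If $\G_{\mathcal C}$ is non-trivial, conjugate it to a group of dilations. Call $u_j$ \emph{singular} if it is within $1/K$ of the zero or the pole of $g_j$. For the other $u_j\in[0,1]$, the number $\log|g_ju_j|$ lies in an interval of length $O(\log K)$. So an index of type (i) has $O(\log K)$ possible grid intervals.

The remaining indices fall into classes, according to their orbit, and each class has at least two members. Within a class, the non-singular coordinates are M\"obius functions of one of them, with $O(\log K)$ choices for each function. Each resulting curve is piecewise monotone in every coordinate, so it meets $O(K)$ cubes. The singular coordinates have $O(1)$ possible intervals. The same bounds hold when $\G_{\mathcal C}$ is trivial.

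There are at most $m/2$ classes. Thus $Z$ meets $O_{m,\ell_0}(K^{m/2}\log^mK)$ cubes, which is a contradiction for large $K$.
\end{proof}

\begin{lemma}\label{many}
Let $Y$ be as in Lemma \ref{one}, and let $Q\subset\R^m$ be a cube of side $r\le1$. Let $b_j$ be real functions on $Q$ with $1/S\le|b_j|\le S$ and $|\nabla b_j|\ll S$. Then, for $0<\eta\le r$, the set
$$\Big\{y\in Q:\ \Big\|\sum_jb_j(y)v^{g_j}(y_j)\Big\|\le\eta\Big\}$$
is covered by $O(S^{4m+1}(r/\eta)^{m/2+1})$ cubes of side $\eta$.
\end{lemma}

\begin{proof}
Cut $Q$ into $O(S^{2m})$ cubes, on each of which $b_j/b_j^0$ is sufficiently close to $1$ for some constants $b_j^0$. For each such cube use boxes with sides $s/|b_j^0|$, starting from one box with $s=Sr$.

Apply \eqref{zoom} on each side of such a box. The first three terms, for all $j$ together, lie in a space $W$ of dimension at most $3m$ that depends only on the box. If $s\ge2\eta/\eta_0$, then after division by $s$ the points of our set satisfy the condition of Lemma \ref{one}. So they meet at most $K^{m/2+1}$ of the subboxes with parameter $s/K$.

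Iterate until $s<2\eta/\eta_0$. We are left with $O((Sr/\eta)^{m/2+1})$ boxes, and each is covered by $O(S^m)$ cubes of side $\eta$.
\end{proof}

\subsection{Proof of Proposition \ref{four}}
We choose the parameters in the following order:
\begin{itemize}
\item a large absolute integer $k$, specified below;
\item $\rho$, such that Lemma \ref{one} applies to $\CM(\ell_0/2,\rho/2)$ with $m=8k$;
\item a small $\eps>0$, and finally a large $A$.
\end{itemize}
Centre the chart at a surface in $\CM(\ell_0,\rho)$. Shrink it so that all $Y_t$ lie in $\CM(\ell_0/2,\rho/2)$. If $S>N^\eps$ the proposition is trivial, so we may assume that $S=N^\eps$.

Multiply $a$ by one member of a smooth partition of unity at scale $1/N$. Take $g_j\in\Omega$ and $F_j=F_t^{l_j}$ with $l_j\le N$. Call the resulting integral $\mathcal I(t)$. We claim that
\begin{equation}\label{moment}
\int_U|\mathcal I(t)|^{2k}dt\ll N^{175-124k}.
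\end{equation}

Fix $t_0\in U$, and let $B_n$ be the ball of radius $n/N$ about $t_0$, for $1\le n\le30$. Apply Lemma \ref{motion} in each variable, with base point $t_0$. This gives
$$\mathcal I(t)=\int b(t,x)e^{iM\Phi(x_t)}dx,\qquad\partial_t^\alpha b\ll S(N\log M)^{|\alpha|},$$
where $x$ runs over $O(1)$ grid cubes of side $1/N$. Let $\mathcal I_Q$ be the part of this integral over a cube $Q$. Let $E_n$ be the maximum of $\int_{B_n}|\mathcal I_Q|^{2k}$ over grid cubes $Q$ of side $N^{-n}$.

\emph{One step of the iteration.} Let $n\le29$, let $Q$ have side $r=N^{-n}$, and put $r'=r/N$. Cover $B_n$ by a smooth partition of unity supported in $B_{n+1}$, at scale
$$\delta=1/(Mr')\le N^{-2}.$$
Let $\psi_1\ge0$ be one of its members, centred at $t_1$. Expand $\int\psi_1|\mathcal I_Q|^{2k}dt$ as an integral over $(x^1,\dots,x^{2k})\in Q^{2k}$. The phase is $M\Psi$, with $\Psi=\sum_j\pm\Phi(x^j_t)$.

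The signs sum to zero, so $\partial_t^\alpha\Psi\ll Sr(\log M)^{|\alpha|}$ by Lemma \ref{motion}. In the variable $(t-t_1)/\delta$, the derivatives of $M\Psi$ of order at least two are therefore $O(SN\delta\log^2M)=O(1)$. The amplitude has derivatives $O(S^{2k})$ in this variable. If $A$ is large, integration by parts shows that the $t$-integral is $O(M^{-8k}\int\psi_1)$ unless
$$|\nabla\Psi(t_1)|\le Sr'.$$

Let $y\in\R^{8k}$ be the list of coordinates of the points $x^j_{t_1}$. It lies in a cube of side $O(r)$. By Lemma \ref{motion}, the last inequality implies
$$\Big\|\sum_{j=1}^{8k}b_j(y)v^{g_j}(y_j)\Big\|\ll Sr'$$
on the surface $Y_{t_1}$. Here the $g_j$ are repeated periodically, and the $b_j$ are partial derivatives of $\pm\Phi$. By Lemma \ref{many} and the first assertion of Lemma \ref{motion}, only $O(S^{O(k)}N^{4k+1})$ tuples of subcubes $Q'\subset Q$ of side $r'$ contain such a point. For small $\eps$ this number is $O(N^{4k+2})$.

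By H\"older's inequality, each such tuple contributes at most $\sum_{Q'}\int\psi_1|\mathcal I_{Q'}|^{2k}$. There are $N^4$ subcubes $Q'$. Summing over $\psi_1$ gives
$$E_n\ll N^{4k+6}E_{n+1}+M^{-8k}|B_1|.$$
Trivially $E_{30}\ll(SN^{-120})^{2k}|B_1|$, and we may assume $S^{2k}\le N$. After $29$ steps we get $E_1\ll N^{175-124k}|B_1|$. This proves \eqref{moment}.

\emph{Uniformity in the data.} By \eqref{moment}, $|\mathcal I(t)|\le N^{-60}$ outside a set of measure $O(N^{175-4k})$.

Consider two choices of data with the same cutoff and the same $l_j$. Suppose that their $g_j$ agree to within $M^{-6}$, and so do the Taylor coefficients of $a$ and $\Phi$ up to order $200$ at the centre of the cutoff. Then the two integrals differ by $O(M^{-3})$ for all $t$. So it suffices to consider $O(N^{C_0})$ choices of data, where $C_0$ is absolute.

Choose $k$ with $4k\ge C_0+177$. By the Borel--Cantelli lemma, for almost every $t$ we have $\mathcal I(t)\ll N^{-60}$ for all $N$ and all data. Summing over the $O(N^4)$ cutoffs gives $N^{-56}=M^{-7/4}$. Finally, expand arbitrary $F_j$ in the $F_t^l$. The terms with $l>N$ are negligible. \qed

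\subsection{Bounds for the diagonal form}
Fix $Y$ as in Proposition \ref{four}. Put $\mathbf D=D\otimes D'\otimes\bar D\otimes\bar D'$, where $\bar D(w)=\overline{D(\bar w)}$. For $L\ge1$ and a pair of size $S$, apply \eqref{horo} with the least $M=N^{32}\ge2SL$. Proposition \ref{four} gives, uniformly in $\mathbf g\in G^4$,
\begin{equation}\label{dist}
\mathbf D\big(\pi(\mathbf g)\,ae^{iL\Phi}\big)\ll S^AL^{1/4-2\theta}.
\end{equation}

Next let $b(x,\xi)$ and $\Psi(x,\xi)$ depend on a further variable $\xi\in[-1,1]$. Suppose that they satisfy the same conditions of size $S$, and that $|\partial_\xi\Psi|+|\partial_\xi^2\Psi|\ge1/S$ on the support of $b$. Then
\begin{equation}\label{avg}
\mathbf D\Big(\pi(\mathbf g)\int be^{iL\Psi}d\xi\Big)\ll S^AL^{-1/4-2\theta}.
\end{equation}
To prove this, assume $S$ is large and cut $b$ smoothly into $S^{O(1)}$ pieces of diameter $S^{-10}$. If $|\partial_\xi\Psi|\ge S^{-5}$ on a piece, integrate by parts. Otherwise $|\partial_\xi^2\Psi|\ge1/2S$ on the $S^{-3}$-neighbourhood of the piece, and there is a unique critical point $\xi(x)$ in that neighbourhood. Stationary phase with parameters writes the integral as $L^{-1/2}ae^{iL\Phi}$, where $\Phi(x)=\Psi(x,\xi(x))$. Since $\partial_j\Phi=\partial_j\Psi$, this pair has size $S^{O(1)}$, uniformly in $L$. Now use \eqref{dist}.

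Let $w_1,w_2$ be two of the translates of $w_T^0$ that occur in $W_J$. Each is an amplitude times $|x-y|^{-iT/2}$. The inner product $\langle r_\Delta w_1,r_\Delta w_2\rangle$ is $G$-invariant, so we may average it smoothly over the maps $x\mapsto x_\xi=x/(1-\xi x)$, $|\xi|\le1/10$. We obtain
$$\langle r_\Delta w_1,r_\Delta w_2\rangle=\int_X\mathbf D\Big(\pi(g)\int be^{iT\Psi}d\xi\Big)dg,\qquad\Psi=\frac12\log\frac{|x'_\xi-y'_\xi|}{|x_\xi-y_\xi|}.$$
Since $\partial_\xi x_\xi=x_\xi^2$, we have
$$2\partial_\xi\Psi=x'_\xi+y'_\xi-x_\xi-y_\xi,\qquad2\partial_\xi^2\Psi=x_\xi'^2+y_\xi'^2-x_\xi^2-y_\xi^2 .$$
The identity $(x-y)^2=2(x^2+y^2)-(x+y)^2$ then shows that, on the support of $b$,
\begin{equation}\label{nondeg}
|\partial_\xi\Psi|+|\partial_\xi^2\Psi|\gg|x-y|\,\big(|x-x'|+|y-y'|\big).
\end{equation}

\emph{Distinct translates.} Their supports are $\gg2^{-J}$ apart. So \eqref{avg} applies with $S=2^{O(J)}$, and the inner product is $O(2^{O(J)}T^{-1/4-2\theta})$.

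\emph{Equal translates.} By invariance we may take $w_1=w_2=w^0_T$. Then $b$ is fixed. Use a Whitney partition of unity relative to the plane $(x,y)=(x',y')$, stopped at scale $1/T$. For each dyadic $s$ with $1/T\ll s\ll1$, it has $O(s^{-2})$ cubes of side $s$. They lie at distance $\asymp s$ from the plane, or at distance $O(s)$ at the last scale.

Rescale such a cube to unit size by elements $p(\cdot,s)$ in the four variables. This produces a factor of absolute value $s^{2+2\theta}$. The phase becomes $L\cdot\Psi/s$ with $L=Ts$. All derivatives of $\Psi/s$ in the new variables are bounded, because $\Psi$ vanishes on the plane for every $\xi$.

By \eqref{nondeg}, the bound \eqref{avg} applies with $S\ll1$. At the last scale $L\asymp1$, and the same bound is trivial. Therefore
$$H_\Delta(w_T^0)\ll\sum_ss^{-2}\,s^{2+2\theta}\,(Ts)^{-1/4-2\theta}\ll T^{-2\theta}.$$

The squared absolute values of the coefficients in $W_J$ sum to $J$. Combining the two cases,
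$$H_\Delta(W_J)\ll T^{-2\theta}\big(J+2^{O(J)}T^{-1/4}\big).$$
Take $J=\lfloor c'\log T\rfloor$ with $c'$ small. By \eqref{window}, the sum of the $d_i$ over $||\lm_i|-T|\le c/J$ is $O(T/\log T)$. A bounded number of such intervals covers the interval in \eqref{logbound}. This proves Theorem \ref{thm2}. \qed

\end{document}
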